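# On Hankel determinants and mesoscopic linear statistics for arbitrary measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gaussian fluctuations of mesoscopic linear statistics are universal for orthogonal polynomial ensembles. For an arbitrary measure on the line with finite moments, the central limit theorem holds at every Lebesgue point of positive density, on every shrinking window that contains a growing number of particles. No Szegő condition, regularity, or convergence of recurrence coefficients is assumed. The same holds for unitary invariant ensembles with a continuous potential, wherever the equilibrium density is continuous and positive. Both results follow from one inequality for Hankel determinants, which separates the quadratic term, as Bradinoff and Duits do for Toeplitz determinants. The inequality also gives bounded higher cumulants at critical regularity, and a central limit theorem for the counting function almost everywhere on the absolutely continuous spectrum.

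## 1. Introduction

Let $\mu$ be a positive Borel measure on $\mathbb R$ with infinite support and finite moments. The *orthogonal polynomial ensemble* of size $n$ is the probability measure on $\mathbb R^n$ proportional to
$$\prod_{i<j}(x_i-x_j)^2\,d\mu(x_1)\cdots d\mu(x_n).$$
We write $X_n(f)=\sum_jf(x_j)$ and $N_n(A)=X_n(1_A)$. Test functions $f$ are real throughout. For bounded $f$, Andréief's identity gives
$$\mathbb E\,e^{tX_n(f)}=\frac{H_n(e^{tf}\mu)}{H_n(\mu)},\qquad H_n(\mu)=\det\Big(\int x^{j+k}d\mu\Big)_{j,k=0}^{n-1}.$$
Our object is the centered logarithm of this ratio, with its expansion at $t=0$,
$$\Psi_n(t;f)=\log\mathbb E\,e^{t(X_n(f)-\mathbb EX_n(f))}=\sum_{m\ge2}C_m^{(n)}(f)\,t^m .$$

A statistic is *mesoscopic* if its test function is
$$f_n(x)=f\big((x-x_0)/\varepsilon_n\big),$$
where $\varepsilon_n\to0$ is much larger than the spacing of the particles near $x_0$. Mesoscopic universality is the prediction that in the bulk, whatever the measure,
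$$X_n(f_n)-\mathbb EX_n(f_n)\to N(0,\sigma^2(f)),\qquad \sigma^2(f)=\frac1{4\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy, \tag{1.1}$$
in distribution. *We show that a condition on $\mu$ at the single point $x_0$ implies (1.1) on all mesoscopic scales. This condition holds at almost every point where the density of $\mu$ is positive.*

### 1.1. Universality on the microscopic and macroscopic scales

The two extreme scales are understood for very general measures. On the microscopic scale, Lubinsky [Lu] obtained the sine kernel for regular measures with a locally continuous and positive weight. Extensions include those of Totik [T2] under a local Szegő condition, of Avila, Last and Simon [ALS] for ergodic Jacobi matrices, and of Levin and Lubinsky [LL] for varying weights. Eichinger, Lukić and Simanek [ELS] then found a purely local sufficient condition, and Eichinger, Lukić and Woracek [ELW] a necessary and sufficient one.

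On the macroscopic scale, Johansson [J] proved a central limit theorem for one-cut potentials. Breuer and Duits [BD3] showed that convergence of the recurrence coefficients suffices, and Duits and Kozhan [DuK] treated the circle.

### 1.2. The mesoscopic problem

Much less is known between these scales. The limit (1.1) was proved for the classical compact groups in [So], for the GUE in [FKS], and for one-cut analytic potentials in [La]. Potentials with several derivatives are treated, for general $\beta$, in [BL, Pe].

The study of general measures was begun by Breuer and Duits. Under weak assumptions on $\mu$ they proved a local law of large numbers [BD1]. They then proved (1.1) for $\varepsilon_n=n^{-a}$ when the recurrence coefficients converge at a rate $n^{-b}$ with $b>a$ [BD2]. This comparison method was extended to the circle [BO] and to sparse perturbations [Of].

All these central limit theorems need a smooth potential or quantitative information on the recurrence coefficients. To our knowledge it has remained open whether (1.1) follows from local assumptions on the measure, as the sine kernel does, even in Lubinsky's setting. We answer this question affirmatively.

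### 1.3. Informal discussion of main results

Our results at critical regularity are modeled on the work of Bradinoff and Duits [BrD] on CUE statistics whose Fourier coefficients are $O(1/|k|)$. For such a function each dyadic scale contributes a bounded amount to the variance. They isolate this quadratic contribution and control the rest through Hilbert–Schmidt norms of off-diagonal corners. The resulting bounds are uniform in the test function and need no local parametrix.

We carry out such a separation for every measure. With
$$\sigma_r^2(f)=\frac1{4\pi^2}\iint_{|x-y|\ge r}\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy,$$
we bound $\Psi_n(t;f)-\frac{t^2}2\sigma_r^2(f)$ by a sum over dyadic intervals. Each term is the local quadratic variation of $f$ times a power of a *defect*. The defect measures how well $|g|^2\mu$, for a polynomial $g$ of degree less than $n$, can imitate a prescribed density near that interval. It is estimated with trial polynomials, so we never need asymptotics of the orthogonal polynomials.

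## 2. Statement of main results

### 2.1. Mesoscopic fluctuations

**Definition 2.1.** We call $x_0$ a *Lebesgue point* of $\mu$ if, for some $w_0>0$,
$$|\mu-w_0\,dx|\big([x_0-r,x_0+r]\big)=o(r),\qquad r\to0.$$

If $\mu'$ is the density of the absolutely continuous part of $\mu$, then almost every point of $\{\mu'>0\}$ is a Lebesgue point.

**Theorem 2.2.** *Let $x_0$ be a Lebesgue point of $\mu$ and let $\varepsilon_n\to0$. Assume either that*
$$\mathbb EN_n\big([x_0-\varepsilon_n,x_0+\varepsilon_n]\big)\to\infty, \tag{2.1}$$
*or that $\mu$ has compact support and $n\varepsilon_n\to\infty$.*

*(i) If $f$ has compact support and is Hölder continuous with exponent $\alpha>1/2$, then $\Psi_n(t;f_n)\to t^2\sigma^2(f)/2$ for all $t\in\mathbb R$. In particular, (1.1) holds.*

*(ii) If moreover $\mu$ has compact support and $c\,dx\le\mu\le C\,dx$ near $x_0$ for some $c,C>0$, then (1.1) holds for every compactly supported $f\in L^2$ with $\sigma^2(f)<\infty$.*

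The exponent in (i) cannot be lowered, since $\sigma^2(f)$ can be infinite when $\alpha=1/2$.

Next let $V:\mathbb R\to\mathbb R$ be continuous, with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Its equilibrium measure $\mu_V$ minimizes $\iint\log|x-y|^{-1}d\nu\,d\nu+\int V\,d\nu$ over probability measures $\nu$.

**Theorem 2.3.** *Suppose that $\mu_V$ has a continuous positive density in a neighborhood of $x_0$. Then the conclusion of Theorem 2.2(i) holds for the measures $e^{-nV}dx$, whenever $\varepsilon_n\to0$ and $n\varepsilon_n\to\infty$.*

### 2.2. Test functions of critical regularity

For an interval $J$, define the quadratic variation by
$$[f]_J^2=\sup\Big\{\sum_j|f(s_{j+1})-f(s_j)|^2:\ s_0<\dots<s_k\text{ in }J\Big\},\qquad [f]=[f]_{\mathbb R}.$$
Among compactly supported functions, it is finite for those of bounded variation and for those in $C^{1/2}$. As in [BrD], each dyadic scale then contributes a bounded amount to $\sigma_r^2(f)$. Unlike the class in [BrD], ours excludes logarithmic singularities.

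**Theorem 2.4.** *Let $\mu$ have compact support, and suppose that $d\mu=w\,dx$ on an open interval $J$, with $w$ positive and Hölder continuous. Let $J_0\subset J$ be a compact interval. There is a constant $A$ such that, for all $n$ and all $f$ supported in $J_0$,*
$$|C_m^{(n)}(f)|\le A\,[f]^m,\qquad m\ge3 .$$
*Moreover $\Psi_n(t;f)=\frac{t^2}2\sigma^2_{1/n}(f)+O(1)$, uniformly for bounded real $t$ and bounded $[f]$.*

The measure is otherwise arbitrary outside $J$, and jumps of $f$ may merge. For globally smooth or analytic weights and separated singularities, Riemann–Hilbert analysis also gives the constant term [DIK, Ch]. We do not identify that term.

**Theorem 2.5.** *Let $\mu$ have compact support. There is a set $\Sigma$ of full Lebesgue measure in $\{\mu'>0\}$ such that*
$$\Psi_n(t;f)=\tfrac{t^2}2\big(\sigma_{1/n}^2(f)+o(\log n)\big),$$
*uniformly for bounded real $t$, in each of the following cases:*

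*(i) $f$ is a compactly supported step function with jumps in $\Sigma$;*

*(ii) $f\in C^{1/2}(\mathbb R)$ is supported in a compact interval on which $\mu'>0$ almost everywhere.*

*In particular, for $a<b$ in $\Sigma$,*
$$\frac{N_n((a,b])-\mathbb EN_n((a,b])}{\pi^{-1}\sqrt{\log n}}\to N(0,1). \tag{2.2}$$

For the sine process, (2.2) is due to Costin and Lebowitz [CL].

### 2.3. A bound valid for every measure

Let $\mathcal P_n$ be the space of complex polynomials of degree less than $n$. For $\operatorname{Im}z>0$ put
$$P_z(x)=\frac{\operatorname{Im}z}{\pi|x-z|^2}.$$
Write $\|\rho\|_*=\sup|\rho|+[\rho]$, and let $\mathcal R$ be the set of $\rho:\mathbb R\to[0,\infty)$ with $\|\rho\|_*\le1$. The norm of a measure is its total variation.

**Definition 2.6.** The *defect* of $\mu$ at $z$ is
$$\delta_n(z)=\sup_{\rho\in\mathcal R}\ \min_{g\in\mathcal P_n}\big\||g|^2\mu-\rho P_z\,dx\big\| .$$

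Taking $g=0$ shows that $\delta_n\le1$. The ensemble and the defect are unchanged when $\mu$ is multiplied by a constant, and both are covariant under increasing affine maps.

For a dyadic interval $I=[a,a+\ell)$, put $I^*=[a,a+3\ell]$ and $z_I=a+i\ell$.

**Theorem 2.7.** *There is an absolute constant $\theta>0$, and for each $T\ge1$ a constant $C_T$, with the following property. Let $\mu$ and $n$ be arbitrary, let $f$ be supported in $[0,1]$ with $[f]\le1$, and let $r=2^{-j}\le1$. For $|\operatorname{Re}t|\le T$ and $|\operatorname{Im}t|\le1$,*
$$\Big|\Psi_n(t;f)-\frac{t^2}2\sigma_r^2(f)\Big|\le C_T|t|^2\Big(\sum_{r\le|I|\le1}\delta_n(z_I)^\theta[f]_{I^*}^2+\sum_{|I|=r}\mathbb EN_n(I)\,[f]_{I^*}^2\Big), \tag{2.3}$$
*where the sums run over dyadic intervals. If $\sum_{|I|\le1}[f]_{I^*}^2<\infty$, this also holds for $r=0$, without the second sum.*

### 2.4. Overview of the proof

The proof has three ingredients, each with a counterpart in [BrD].

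**2.4.1. Commutators.** In [BrD], the Baker–Campbell–Hausdorff formula organizes the higher cumulants into nested commutators of Toeplitz operators. We have no Toeplitz structure. We use instead the projection $\Pi_t$ associated with the tilted measure $e^{tf}\mu$, which satisfies
$$\dot\Pi_t=\tfrac12[\Pi_t,[\Pi_t,f]],\qquad \Psi_n''(t;f)=-\tfrac12\operatorname{Tr}[\Pi_t,f]^2 .$$
Thus $\Pi_t$ sums a series of nested commutators, and we estimate it without expanding. Reading $\Psi_n''$ as a variance in a tilted ensemble is a known device; see [Pa].

**2.4.2. Separated corners.** The estimates of [BrD, Section 5] rest on the fact that corners with a dyadic separation have bounded Hilbert–Schmidt norm. We show that the kernel of $\Pi_t$ has this property on every Whitney box, for every measure. The rank-one structure behind this is also used in [BD2], and Whitney separation is used for Fourier concentration operators in [KL].

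**2.4.3. Factorization.** In [BrD], the Wiener–Hopf factors of $e^{tf}$ are removed by triangularity. We factor densities such as $e^{-tf}$ on each scale separately and absorb the factor into a trial polynomial. An argument from the proof of Rakhmanov's theorem then shows that a box with small defect contributes a universal amount to $\Psi_n''(t;f)$, nearly independent of $t$. Up to a small error, such a box affects only the quadratic term.

### 2.5. Overview of the rest of the paper

Section 3 gives examples and Section 4 collects background. Section 5 estimates one box in terms of the defect, and Section 6 estimates the defect. The theorems are proved in Section 7.

## 3. Examples

Let $p_k$ be the orthonormal polynomials of $\mu$, with recurrence $xp_k=a_{k+1}p_{k+1}+b_{k+1}p_k+a_kp_{k-1}$. The Christoffel–Darboux kernel is
$$K_n(x,y)=\sum_{k<n}p_k(x)p_k(y)=a_n\frac{p_n(x)p_{n-1}(y)-p_{n-1}(x)p_n(y)}{x-y}. \tag{3.1}$$

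### 3.1. Measures covered by the theorems

Let $\mu$ be Lebesgue measure on a compact nowhere dense set of positive measure. Theorem 2.2(i) applies at every density point of the set, although the Szegő condition fails on every interval. Adding a compactly supported singular measure preserves the conclusion almost everywhere on the set.

If $a_k=1$ and $(b_k)\in\ell^2$, then $\mu'>0$ almost everywhere on $[-2,2]$ by [DK]. Hence (1.1) holds at almost every $x_0\in[-2,2]$ on all scales $1/n\ll\varepsilon_n\ll1$, with no pointwise rate of decay for $b_k$.

### 3.2. The sine kernel does not imply mesoscopic universality

Let $b_k=0$. Let $a_k=1/2$ if $k=4^j$ or $k=4^j+2^j+1$ for some $j\ge1$, and $a_k=1$ otherwise. We compare this with the free case $a_k\equiv1$.

At $x=0$ the one-step transfer matrix is $\operatorname{diag}(1/a_k,a_k)$ times a rotation by $\pi/2$, so two defects at odd distance cancel. The transfer matrices at $0$ are therefore bounded, and they equal the free ones outside a set of indices of density zero.

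By variation of constants and Gronwall's inequality, $p_k(\xi/n)$ is bounded for $k\le n$ and bounded $\xi$. Outside the exceptional indices it differs from its free value by $o(1)$, uniformly. Hence $n^{-1}K_n(\xi/n,\xi'/n)$ has the same sine kernel limit as in the free case.

Now take $n=4^j$ and $\varepsilon_n=n^{-1/4}$, and cut the Jacobi matrix at the entry $a_n$. Both halves are free up to distance $\sqrt n$ from the cut. By the Combes–Thomas estimate, their Weyl functions at $\varepsilon_n\xi$ tend to $i$ whenever $\operatorname{Im}\xi>0$. The block of the resolvent with indices $n-1,n$ thus tends to
$$\begin{pmatrix}-i&1/2\\1/2&-i\end{pmatrix}^{-1}=\frac45\begin{pmatrix}i&1/2\\1/2&i\end{pmatrix}.$$
So for $k,l\in\{n-1,n\}$, the measure $\varepsilon_n^{-1}p_kp_l\,\mu$, in the variable $s=x/\varepsilon_n$, converges to $\frac4{5\pi}\delta_{kl}\,ds$, weakly with weight $(1+s^2)^{-1}$. Formulas (3.1) and (4.3) below give
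$$\operatorname{Var}X_n(f_n)\to\tfrac{16}{25}\,\sigma^2(f),\qquad f\in C_c^1 .$$
The centered exponential moments are bounded by Theorem 2.7, so (1.1) fails for $f\ne0$. The Lebesgue point condition therefore cannot be replaced by the sine kernel limit.

## 4. Preliminaries

### 4.1. Two elementary estimates

The norm $\|\cdot\|_*$ is submultiplicative and invariant under monotone changes of variable, and $[f]$ is at most the total variation of $f$. Splitting $\mathbb R$ into arithmetic progressions gives
$$\sum_{|I|=\ell}[f]_{I^*}^2\le3[f]^2,\qquad\int|f(x+h)-f(x)|^2dx\le|h|\,[f]^2 . \tag{4.1}$$
In particular, $|\sigma_r^2(f)-\sigma_{r'}^2(f)|\le[f]^2|\log(r/r')|$.

Let $J_1$ be a compact subinterval of a bounded open interval $J$. The orthonormal Legendre polynomials of $J$ are uniformly bounded on $J_1$, so
$$|p(x)|^2\le Cn\int_J|p(s)|^2ds,\qquad p\in\mathcal P_n,\ x\in J_1. \tag{4.2}$$
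Thus $K_n(x,x)\le Cn$ on $J_1$ if $\mu\ge c\,dx$ on $J$. Recall that $\mathbb EN_n(A)=\int_AK_n(x,x)\,d\mu$.

### 4.2. The tilted projection

Let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto $\mathcal P_n$, and suppose $|f|\le1$. Put $M_t=\Pi e^{tf}\Pi$, acting on $\mathcal P_n$, so that $\mathbb Ee^{tX_n(f)}=\det M_t$.

For $|\operatorname{Im}t|\le3/2$ we have $\operatorname{Re}e^{tf}\ge e^{-|\operatorname{Re}t|}\cos(3/2)>0$. Hence $M_t$ is invertible and $\Psi_n$ is analytic on this strip. Define
$$\Pi_t=e^{tf/2}\,\Pi M_t^{-1}\Pi\,e^{tf/2}.$$
This is an idempotent with range $e^{tf/2}\mathcal P_n$ and norm at most $Ce^{2|\operatorname{Re}t|}$. Its kernel $k_t(x,y)$ is symmetric. Differentiating $\log\det M_t$ twice gives
$$\Psi_n''(t;f)=\operatorname{Tr}\Pi_tf^2-\operatorname{Tr}(\Pi_tf)^2=\iint_{x<y}(f(x)-f(y))^2k_t(x,y)^2\,d\mu\,d\mu . \tag{4.3}$$
For real $t$, the measure $k_t^2\,\mu\otimes\mu$ is exactly $K_n^2\,\mu\otimes\mu$ formed with $e^{tf}\mu$ in place of $\mu$.

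### 4.3. Passing to the circle

Fix $z$ with $\operatorname{Im}z>0$ and let $b_z(x)=(x-z)/(x-\bar z)$. This map sends $P_z\,dx$ to normalized arc length $m$ on the unit circle $\mathbb T$, and
$$|b_z(x)-b_z(y)|^2=4\pi^2P_z(x)P_z(y)(x-y)^2. \tag{4.4}$$
We identify functions and measures on $\mathbb R$ with their images on $\mathbb T$.

Let $\nu$ be the image of $|x-z|^{2n-2}\mu$. The formula $\hat g(b_z(x))=g(x)/(x-\bar z)^{n-1}$ defines a bijection $g\mapsto\hat g$ of $\mathcal P_n$, and $|g|^2\mu=|\hat g|^2\nu$. Consequently $K_n^2\,\mu\otimes\mu=|K^\nu_n|^2\,\nu\otimes\nu$, where $K_n^\nu$ is the reproducing kernel of $\mathcal P_n$ in $L^2(\nu)$. For fixed $z$, this reduction is familiar from López Lagomasino's theory of varying measures [Lo]. Here $z$ will approach the real line.

Let $\varphi$ be the orthonormal polynomial of degree $n$ for $\nu$, and put
$$\varphi^*(\zeta)=\zeta^n\overline{\varphi(1/\bar\zeta)},\qquad B=\varphi/\varphi^*,\qquad\lambda=|\varphi|^2\nu .$$
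Then $\lambda$ is a probability measure and $|B|=1$ on $\mathbb T$. We use three classical facts [Si, Sections 1.7 and 2.2]. First, $\varphi^*$ has no zeros in the closed disc. Second, the Bernstein–Szegő identity gives
$$\int|\hat g/\varphi|^2\,dm=\int|\hat g|^2\,d\nu,\qquad\hat g\in\mathcal P_n. \tag{4.5}$$
Third, $(1-\zeta\bar\xi)K_n^\nu(\zeta,\xi)=\varphi^*(\zeta)\overline{\varphi^*(\xi)}-\varphi(\zeta)\overline{\varphi(\xi)}$. Taking squared moduli, we obtain
$$|b_z(x)-b_z(y)|^2K_n(x,y)^2\,\mu\otimes\mu=2\big(1-\operatorname{Re}B(\zeta)\overline{B(\xi)}\big)\,\lambda\otimes\lambda, \tag{4.6}$$
where $\zeta=b_z(x)$ and $\xi=b_z(y)$.

### 4.4. Weighted approximation

The following result is needed only for Theorem 2.3.

**Theorem 4.1** (Totik [T1]; see also [ST, Section VI.1]). *Let $V$ be as in Section 2.1, and suppose that $\mu_V$ has a continuous positive density on an open interval $J$. For every $\chi\in C_c(J)$ there are polynomials $S_k$ of degree at most $k$ such that $S_ke^{-kV/2}\to\chi$ uniformly on $\mathbb R$.*

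## 5. Bounds on commutators

Throughout this section $f$ is supported in $[0,1]$ and $[f]\le1$, so $|f|\le1$. For dyadic $I$ with $|I|\le1$, define the box
$$W_I=\{(x,y):x\in I,\ |I|\le y-x<2|I|\}.$$
These boxes partition $\{0<y-x<2\}$. We add one more box,
$$W_\infty=\{(x,y):y-x\ge2,\ \text{and }x\in[0,1]\text{ or }y\in[0,1]\},$$
and associate with it the interval $I=[0,1)$. For any box $W$, put
$$v_W(t)=\iint_W(f(x)-f(y))^2k_t(x,y)^2\,d\mu\,d\mu,\qquad s_W=\iint_W\frac{(f(x)-f(y))^2}{2\pi^2(x-y)^2}\,dx\,dy .$$

**Proposition 5.1.** *There is an absolute $\theta>0$ such that, for every box $W$ with associated interval $I$,*
$$|v_W(t)-s_W|\le C_T\,\delta_n(z_I)^\theta\,[f]_{I^*}^2,\qquad|\operatorname{Re}t|\le T,\ |\operatorname{Im}t|\le1 .$$

### 5.1. A Hilbert–Schmidt bound

**Lemma 5.2.** *For $\operatorname{Im}z>0$ and $|\operatorname{Im}t|\le3/2$,*
$$\iint|b_z(x)-b_z(y)|^2|k_t(x,y)|^2\,d\mu\,d\mu\le8\|\Pi_t\|^2 .$$

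*Proof.* If $p\in\mathcal P_n$ and $p(\bar z)=0$, then $b_zp\in\mathcal P_n$. Hence $(1-\Pi_t)b_z\Pi_t$ has rank at most one, and so does its transpose $\Pi_tb_z(1-\Pi_t)$. Their difference $[b_z,\Pi_t]$ has rank at most two and norm at most $2\|\Pi_t\|$. The integral is its squared Hilbert–Schmidt norm. ∎

### 5.2. A quantitative Rakhmanov lemma

The next proof adapts the Cauchy–Schwarz argument of Rakhmanov [Ra] and of Máté, Nevai and Totik [MNT]; see [Si, Chapter 9]. What matters here is that the constants do not depend on the measure.

**Lemma 5.3.** *With the notation of Section 4.3 and $\delta=\delta_n(z)$,*
$$\|\lambda-m\|\le6\sqrt\delta,\qquad\Big|\int B\rho\,dm\Big|\le9\sqrt\delta\quad\text{for all }\rho\in\mathcal R .$$

*Proof.* Let $F^2$, with $F\ge0$, be the density of the absolutely continuous part of $\lambda$. Then $\int F^2dm\le1$. Given $\rho\in\mathcal R$, choose $\hat g\in\mathcal P_n$ with $\||\hat g|^2\nu-\rho m\|\le\delta$, and put $H=|\hat g/\varphi|$. Comparing absolutely continuous parts, and using (4.5), we get
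$$\int|F^2H^2-\rho|\,dm\le\delta,\qquad\int H^2dm\le\int\rho\,dm+\delta . \tag{5.1}$$

First take $\rho=1$. Since $|FH-1|\le|F^2H^2-1|$, we have $\int|FH-1|\,dm\le\delta$. Therefore
$$\int(F-H)^2dm\le1+(1+\delta)-2(1-\delta)=3\delta .$$
Writing $F^2-1=F(F-H)+(FH-1)$ gives
$$\int|F^2-1|\,dm\le\sqrt{3\delta}+\delta\le3\sqrt\delta . \tag{5.2}$$
The singular part of $\lambda$ has mass $1-\int F^2dm\le3\sqrt\delta$. This proves the first bound.

Now let $\rho$ be general, with its own $\hat g$ and $H$. On the set where $H^2<\rho\le1$,
$$\rho-H^2\le|\rho-F^2H^2|+|F^2-1| .$$
By (5.1) and (5.2),
$$\int|\rho-H^2|\,dm=2\int(\rho-H^2)_+\,dm+\int(H^2-\rho)\,dm\le3\delta+6\sqrt\delta\le9\sqrt\delta .$$
On $\mathbb T$ we have $BH^2=\zeta^n|\hat g|^2/(\varphi^*)^2$. The numerator is a polynomial that vanishes at $0$, because $\deg\hat g<n$. Thus $\int BH^2dm=0$, and the second bound follows. ∎

**Corollary 5.4.** *Let $\Phi\ge0$ be a Borel function with $\|\Phi(\cdot,y)\|_*\le1$ for every $y$. Then*
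$$\Big|\iint\Phi\,|b_z(x)-b_z(y)|^2K_n(x,y)^2\,d\mu\,d\mu-2\iint\Phi\,P_z(x)P_z(y)\,dx\,dy\Big|\le66\sqrt{\delta_n(z)} .$$

*Proof.* Apply (4.6). Replacing $\lambda\otimes\lambda$ by $m\otimes m$ costs at most $8\|\lambda-m\|\le48\sqrt\delta$. The term containing $B$ is then at most $18\sqrt\delta$, by integrating first in $x$. ∎

### 5.3. Proof of Proposition 5.1

Put $z=z_I$. By (4.4), $|b_z(x)-b_z(y)|\ge2/5$ on $W$. Set
$$\Phi(x,y)=1_W(x,y)\,\frac{(f(x)-f(y))^2}{|b_z(x)-b_z(y)|^2}.$$
For fixed $y$, the section of $W$ is an interval. On it, $|b_z(x)-b_z(y)|^{-2}$ is bounded and is a quadratic polynomial in $1/(x-y)$, so its total variation is bounded by an absolute constant.

The function $1_W(\cdot,y)(f-f(y))$ has $\|\cdot\|_*$-norm at most $C[f]_{I^*}$. For $W_\infty$ this uses $[f]^2\le2[f]^2_{[0,3]}$. Hence
$$\|\Phi(\cdot,y)\|_*\le C[f]_{I^*}^2 . \tag{5.3}$$
By (4.4), $s_W=2\iint\Phi\,P_z(x)P_z(y)\,dx\,dy$. Lemma 5.2 and (5.3) now give
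$$|v_W(t)-s_W|\le C_T[f]_{I^*}^2,\qquad|\operatorname{Re}t|\le T+1,\ |\operatorname{Im}t|\le3/2 . \tag{5.4}$$

For real $t$ and $\rho\in\mathcal R$,
$$\big\||g|^2e^{tf}\mu-\rho P_z\,dx\big\|\le e^{|t|}\big\||g|^2\mu-e^{-tf}\rho P_z\,dx\big\|,$$
and $\|e^{-tf}\rho\|_*\le(1+|t|)e^{|t|}$. By homogeneity, the defect of $e^{tf}\mu$ is at most $(1+|t|)e^{2|t|}\delta_n(z)$. Corollary 5.4, applied to $e^{tf}\mu$, yields
$$|v_W(t)-s_W|\le C_T\sqrt{\delta_n(z)}\,[f]_{I^*}^2,\qquad-T-1\le t\le T+1 . \tag{5.5}$$

The function $v_W$ is analytic. Given $t_0$ with $|\operatorname{Re}t_0|\le T$ and $0<\operatorname{Im}t_0\le1$, consider the rectangle $|\operatorname{Re}(t-t_0)|<1$, $0<\operatorname{Im}t<3/2$. Seen from $t_0$, its real side has harmonic measure at least an absolute constant $2\theta>0$. The two-constants theorem, with (5.4) and (5.5), proves the bound at $t_0$. The lower half-plane follows by conjugation. ∎

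## 6. Bounds on the defect

We write $\eta=\operatorname{Im}z$ and
$$\omega(z)=\inf_{w>0}\int P_z\,d\big|w^{-1}\mu-dx\big| .$$
At a Lebesgue point $x_0$, the measure $|w_0^{-1}\mu-dx|$ has derivative zero. Its Poisson integral, and hence $\omega(z)$, therefore tends to zero as $z\to x_0$ nontangentially.

### 6.1. Factorization

**Lemma 6.1.** *For $\rho\in\mathcal R$ and $k\ge1$ there is a polynomial $q$ of degree at most $k$, with $|q|\le1$ on $\mathbb T$, such that*
$$u(x)=\sqrt{\eta/\pi}\;\frac{q(b_z(x))}{x-\bar z}$$
*satisfies $|u|^2\le P_z$ and $\int\big||u|^2-\rho P_z\big|\,dx\le Ck^{-1/2}$. Consequently,*
$$\big\||u|^2\mu-\rho P_z\,dx\big\|\le\int P_z\,d|\mu-dx|+Ck^{-1/2}. \tag{6.1}$$

*Proof.* Regard $\rho$ as a function on $\mathbb T$. As in (4.1), rotating it by an angle $h$ changes it by at most $C|h|^{1/2}$ in $L^2(m)$. Its Fejér mean of order $k$ therefore lies within $Ck^{-1/2}$ of $\rho$ in $L^1(m)$. This mean takes values in $[0,1]$, so it equals $|q|^2$ by the Fejér–Riesz theorem. Finally, $|u|^2=|q\circ b_z|^2P_z$. ∎

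It remains to replace the rational function $u$ by a polynomial.

### 6.2. Measures with compact support

Let $R\ge1$ and $\eta\le1$, and let $T_d$ be the Chebyshev polynomial of degree $d\ge1$. Put
$$Q(x)=T_d(x/R),\qquad h(x)=\big(1-Q(x)/Q(\bar z)\big)^{k+1}. \tag{6.2}$$
The only pole of $u$ is at $\bar z$, of order at most $k+1$, and $u$ vanishes at infinity. Hence $uh\in\mathcal P_{(k+1)d}$.

If $\bar z/R=\cos(a+ib)$, then $\sinh|b|\ge\eta/R$ and $|Q(\bar z)|\ge\sinh(d|b|)$. Thus
$$|Q|\le1\text{ on }[-R,R],\qquad|Q(\bar z)|\ge\sinh\big(d\eta/(2R)\big). \tag{6.3}$$

**Proposition 6.2.** *If $\mu$ is supported in $[-R,R]$, then for $0<\eta\le1$,*
$$\delta_n(z)\le C_R\big(\omega(z)+(n\eta)^{-1/4}\big).$$

*Proof.* Since $\delta_n\le1$, we may assume that $n\eta$ is large. Choose $k=\lfloor\sqrt{n\eta}\rfloor$ and $d=\lfloor n/(k+1)\rfloor$. Then $d\eta\ge k/4$, and (6.3) gives $\big||h|^2-1\big|\le Cke^{-ck}$ on the support of $\mu$.

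Take $g=uh\in\mathcal P_n$. Using (6.1) and $\int|u|^2d\mu\le1+\int P_z\,d|\mu-dx|$, we get
$$\delta_n(z)\le C\Big(\int P_z\,d|\mu-dx|+k^{-1/2}\Big).$$
Apply this to $w^{-1}\mu$ and take the infimum over $w$. ∎

### 6.3. General measures

**Proposition 6.3.** *Under the assumptions of Theorem 2.2, $\delta_n(x_0+\varepsilon_n\xi)\to0$ for every $\xi$ with $\operatorname{Im}\xi>0$.*

*Proof.* If the support is compact and $n\varepsilon_n\to\infty$, use Proposition 6.2. Otherwise (2.1) holds, and we normalize $w_0=1$. The window in (2.1) has $\mu$-measure $O(\varepsilon_n)$, so it contains points $s_n$ with $\varepsilon_nK_n(s_n,s_n)\to\infty$.

Consider the analytic $L^2(\mu)$-valued functions
$$F_n(\tau)=\sqrt{\varepsilon_n}\,(1-\Pi)\frac1{x-s_n-\varepsilon_n\tau},\qquad\operatorname{Im}\tau<0 .$$
They are locally uniformly bounded, because the Poisson integral of $\mu$ is nontangentially bounded at $x_0$.

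Let $y>0$ and $\zeta=s_n-i\varepsilon_ny$. The polynomial
$$S(x)=\sum_{j<n}p_j(x)\overline{p_j(\zeta)}\Big/\sum_{j<n}|p_j(\zeta)|^2$$
satisfies $S(\zeta)=1$. Each $p_j$ has only real zeros, so $|p_j(\zeta)|\ge|p_j(s_n)|$ and $\|S\|^2\le1/K_n(s_n,s_n)$. Since $(1-S(x))/(x-\zeta)\in\mathcal P_n$,
$$\|F_n(-iy)\|^2\le\varepsilon_n\Big\|\frac{S}{x-\zeta}\Big\|^2\le\frac1{y^2\varepsilon_nK_n(s_n,s_n)}\to0 .$$
Apply Vitali's theorem to $\langle F_n,e_n\rangle$ for arbitrary unit vectors $e_n$. It follows that $F_n$ and all its derivatives tend to zero in norm, locally uniformly.

Now fix $k$, let $z=x_0+\varepsilon_n\xi$, and take $u$ from Lemma 6.1. Since $b_z(x)=1-2i\eta/(x-\bar z)$, the function $u$ is a linear combination of
$$\varepsilon_n^{j+1/2}(x-\bar z)^{-j-1},\qquad0\le j\le k,$$
with coefficients bounded independently of $n$ and $\rho$. The operator $1-\Pi$ maps these functions to $F_n^{(j)}(\tau_n)/j!$, where $\tau_n=(\bar z-s_n)/\varepsilon_n$ stays in a compact subset of the lower half-plane.

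Thus $\|u-\Pi u\|\to0$ uniformly in $\rho$, while $\|u\|$ stays bounded. Taking $g=\Pi u$ and using (6.1) gives $\limsup_n\delta_n(z)\le Ck^{-1/2}$. Let $k\to\infty$. ∎

### 6.4. Varying weights

**Proposition 6.4.** *Under the assumptions of Theorem 2.3, the defect of $e^{-nV}dx$ satisfies $\delta_n(x_0+\varepsilon_n\xi)\to0$ for every $\xi$ with $\operatorname{Im}\xi>0$.*

*Proof.* We may assume that $x_0=0$, that $V(0)=0$, and that $\mu_V$ has a continuous positive density on $(-3a,3a)$. We first modify $V$ so as to reserve a fraction of the degree.

Let $\nu_s$ be the arcsine measure of $[-s,s]$. Its Green function is $\Gamma_s(x)=\int\log|x-y|\,d\nu_s(y)+\log(2/s)$. Put
$$\bar\nu=\frac1a\int_a^{2a}\nu_s\,ds,\qquad\Gamma=\frac1a\int_a^{2a}\Gamma_s\,ds .$$
Then $\bar\nu$ has a continuous density supported in $[-2a,2a]$. The function $\Gamma$ is continuous and nonnegative, and it vanishes on $[-a,a]$.

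For a small fixed $\gamma>0$, the measure $(\mu_V-\gamma\bar\nu)/(1-\gamma)$ is a probability measure with the same support as $\mu_V$. It has a continuous positive density on $(-3a,3a)$. By the variational characterization [ST, Theorems I.1.3 and I.3.3], it is the equilibrium measure of
$$\widetilde V=(V-2\gamma\Gamma)/(1-\gamma).$$
Apply Theorem 4.1 to $\widetilde V$, with $\chi\in C_c((-a,a))$ and $\chi(0)=1$. Let $S$ be the resulting polynomial of degree at most $\lfloor(1-\gamma)n\rfloor$. Since $nV=(1-\gamma)n\widetilde V+2\gamma n\Gamma$, and $\widetilde V$ is bounded below and vanishes at $0$, we have
$$|S|^2e^{-nV}\le Ce^{-2\gamma n\Gamma}\text{ on }\mathbb R,\qquad|S(x)|^2e^{-nV(x)}\to1\text{ as }n\to\infty,\ x\to0 .$$

Fix $k$, let $z=\varepsilon_n\xi$, and define $h$ by (6.2), with $R=\max(1,2a)$ and $d=\lfloor\gamma n/(k+1)\rfloor$. By (6.3), $h\to1$ uniformly on $[-R,R]$. On $\mathbb R$ we have $|Q|\le e^{d\Gamma_R}\le e^{d\Gamma}$, so $|h|\le2^{k+1}e^{\gamma n\Gamma}$ for large $n$.

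The polynomial $g=Suh$ belongs to $\mathcal P_n$, and $|g|^2e^{-nV}=|u|^2L_n$ with $L_n=|Sh|^2e^{-nV}$. The functions $L_n$ are uniformly bounded, do not depend on $\rho$, and tend to $1$ as $n\to\infty$ and $x\to0$. Thus $\int|L_n-1|P_z\,dx\to0$. Lemma 6.1 gives $\limsup_n\delta_n(z)\le Ck^{-1/2}$, and we let $k\to\infty$. ∎

## 7. Proof of main results

### 7.1. The general bound

*Proof of Theorem 2.7.* Split the integral (4.3) into the boxes $W_I$ with $r\le|I|\le1$, the box $W_\infty$, and the strip $0<y-x<r$. The integrand vanishes elsewhere. The numbers $s_W$ for these boxes sum to $\sigma_r^2(f)$, and Proposition 5.1 bounds the errors.

If $(x,y)$ is in the strip and $x\in I$ with $|I|=r$, then $|f(x)-f(y)|\le[f]_{I^*}$. The definition of $\Pi_t$ gives, for Hilbert–Schmidt norms,
$$\iint_{x\in I}|k_t|^2\,d\mu\,d\mu=\|1_I\Pi_t\|_2^2\le C_T\|1_I\Pi\|_2^2=C_T\,\mathbb EN_n(I).$$
Hence $|\Psi_n''(t;f)-\sigma_r^2(f)|$ is at most $C_T$ times the bracket in (2.3). Integrate twice along the segment from $0$ to $t$, using $\Psi_n(0;f)=\Psi_n'(0;f)=0$.

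For $r=0$ there is no strip, and $\sigma^2(f)<\infty$ because $s_W\le C[f]_{I^*}^2$. ∎

In each application we make an affine change of variable and absorb a constant factor of $f$ into $t$, so that $f$ is supported in $[0,1]$ and $[f]\le1$.

### 7.2. Hölder test functions

*Proof of Theorems 2.2(i) and 2.3.* Rescale the measure by $x\mapsto(x-x_0)/\varepsilon_n$, so that the test function no longer depends on $n$. We have $[f]^2_{I^*}\le C|I|^{2\alpha}$, and only $O(1/\ell)$ intervals of length $\ell$ contribute. As $2\alpha>1$, the sum $\sum_{|I|\le1}[f]^2_{I^*}$ is finite.

For each fixed $I$, the defect of the rescaled measure at $z_I$ tends to zero, by Proposition 6.3 or 6.4. Theorem 2.7 with $r=0$ and dominated convergence give $\Psi_n(t;f_n)\to t^2\sigma^2(f)/2$ for all real $t$. This implies (1.1). ∎

### 7.3. Test functions with finite variance

**Proposition 7.1.** *Let $\mu$ have compact support, with $c\,dx\le\mu\le C\,dx$ on an open interval $J$. Let $J_0\subset J$ be a compact interval. Then $\operatorname{Var}X_n(f)\le C'\sigma^2(f)$ for all $n$ and all $f\in L^2$ supported in $J_0$.*

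*Proof.* The variance equals $\|(1-\Pi)f\Pi\|_2^2$. This is the squared Hilbert–Schmidt norm of the map $p\mapsto fp$ from $\mathcal P_n$ to $L^2(\mu)/\mathcal P_n$. Passing to a comparable measure changes the norms on both spaces by bounded factors. We may therefore assume that $\mu=dx$ on $J$. Choose a compact interval $J_1\subset J$ that contains $J_0$ in its interior.

For real symmetric $2\times2$ matrices, put $\langle A,A'\rangle=\operatorname{Tr}(A\operatorname{adj}A')$. This form is bilinear and monotone on positive semidefinite matrices, and $\langle A,A\rangle=2\det A$. Define
$$v=\sqrt{a_n}\,(p_n,p_{n-1})^T,\qquad Y=vv^T,\qquad A(z)=2\pi\int Y\,P_z\,d\mu .$$
By (3.1),
$$(x-y)^2K_n(x,y)^2=\langle Y(x),Y(y)\rangle. \tag{7.1}$$

Let $z=s+i\eta$, $\delta=\delta_n(z)$, and $z',z''\in\{s+i\eta,s+2i\eta\}$. Apply Corollary 5.4 to a constant multiple of $P_{z'}(x)P_{z''}(y)/(P_z(x)P_z(y))$. By (4.4) and (7.1),
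$$\langle A(z'),A(z'')\rangle=2+O(\sqrt\delta). \tag{7.2}$$
For small $\delta$, the matrix $A(s+i\eta)A(s+2i\eta)^{-1}$ therefore has trace $2+O(\sqrt\delta)$ and determinant $1+O(\sqrt\delta)$. Its eigenvalues are $1+O(\delta^{1/4})$. Since also $P_{s+i\eta}\le2P_{s+2i\eta}$, we have for every value of $\delta$
$$A(s+i\eta)\le(1+C\delta^{1/4})\,A(s+2i\eta).$$

For $s\in J_1$, Proposition 6.2 gives $\delta\le C(\eta+(n\eta)^{-1/4})$. The product of the factors $1+C\delta^{1/4}$ over $\eta=2^j/n\le1$, $j\ge0$, is thus bounded. Comparing Poisson kernels at the last step, we get
$$A(s+i/n)\le CA(i),\qquad s\in J_1 .$$

Let $Q_s(x)=(-1)^nT_{2n+1}(y)/((2n+1)y)$, where $y=(x-s)/|J|$. Then $Q_s(s)=1$ and $|Q_s(x)|\le C/(1+n|x-s|)$ on $J$. For $p$ of degree at most $n$, inequality (4.2) applied to $pQ_s$ gives
$$|p(s)|^2\le C\int|p|^2P_{s+i/n}\,d\mu .$$
Taking for $p$ the linear combinations of the entries of $v$, we conclude that $Y(s)\le CA(i)$ on $J_1$.

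By (7.2), $\langle A(i),A(i)\rangle\le C$. Hence (7.1) gives $(x-y)^2K_n(x,y)^2\le C$ on $J_1\times J_1$. For $x\in J_0$ and $y\notin J_1$ we have $(x-y)^2P_i(y)\ge c$, so
$$\int_{\mathbb R\setminus J_1}K_n(x,y)^2\,d\mu(y)\le C\langle Y(x),A(i)\rangle\le C .$$
Therefore
$$\operatorname{Var}X_n(f)=\frac12\iint(f(x)-f(y))^2K_n(x,y)^2\,d\mu\,d\mu\le C\sigma^2(f)+C\int f^2dx .$$
The last integral is at most $C\sigma^2(f)$, because $f$ vanishes outside $J_0$. ∎

*Proof of Theorem 2.2(ii).* By mollification there are $g\in C_c^\infty$ with $\sigma^2(f-g)$ arbitrarily small. The functional $\sigma^2$ is invariant under affine changes of variable. For large $n$, Proposition 7.1 therefore gives
$$\operatorname{Var}X_n(f_n-g_n)\le C'\sigma^2(f-g).$$
Part (i) applies to $g$, and (1.1) for $f$ follows by approximation. ∎

### 7.4. Critical test functions

*Proof of Theorem 2.4.* Normalize so that $J_0=[0,1]$ and $[f]=1$, and choose a dyadic $r\asymp1/n$. Let $\alpha\in(0,1)$ be a Hölder exponent of $w$.

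If $I^*$ meets $J_0$ and $|I|$ is small, then $\omega(z_I)\le C|I|^\alpha$. Proposition 6.2 and the bound $\delta_n\le1$ give, for all contributing intervals,
$$\delta_n(z_I)\le C\big(|I|^\alpha+(n|I|)^{-1/4}\big).$$
By (4.1), the first sum in (2.3) is at most
$$C\sum_{\substack{\ell\text{ dyadic}\\ r\le\ell\le1}}\big(\ell^{\alpha\theta}+(n\ell)^{-\theta/4}\big)\le C .$$
The second sum is bounded by (4.1) and (4.2). Changing $r$ by a bounded factor changes $\sigma_r^2(f)$ by $O(1)$, which proves the estimate for $\Psi_n$.

Cauchy's formula on $|t|=1$ bounds $C_m^{(n)}(f)$ uniformly in $m\ge3$. Homogeneity restores the factor $[f]^m$. ∎

*Proof of Theorem 2.5.* The measure $K_{2^j}(x,x)\,d\mu$ has mass $2^j$. Its Hardy–Littlewood maximal function therefore exceeds $j^22^j$ only on a set of Lebesgue measure $O(j^{-2})$. Since $K_n(x,x)$ increases with $n$, the Borel–Cantelli lemma shows that almost every $a$ satisfies
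$$\mathbb EN_n([a-s,a+s])\le C_a\,s\,n\log^2n\qquad\text{for all }s>0,\ n\ge2 . \tag{7.3}$$
Let $\Sigma$ be the set of Lebesgue points that satisfy (7.3).

In case (i), choose a dyadic $r\asymp1/(n\log^2n)$. Only intervals $I$ for which $I^*$ contains a jump contribute to (2.3), and there are boundedly many on each scale. The second sum is $O(1)$ by (7.3).

As $|I|\to0$, the points $z_I$ approach the jumps nontangentially, so $\omega(z_I)\to0$. By Proposition 6.2, the first sum is $o(\log n)$ over the scales $|I|\ge1/n$. Over the remaining scales it is $O(\log\log n)$, since $\delta_n\le1$. Finally, $\sigma_r^2(f)-\sigma_{1/n}^2(f)=O(\log\log n)$.

In case (ii), normalize the interval to $[0,1]$ and choose a dyadic $r\asymp1/n$. Now $[f]^2_{I^*}\le C|I|$, so the second sum is at most $Crn=O(1)$. Almost every point of $[0,1]$ is a Lebesgue point. Dominated convergence therefore gives
$$\sum_{|I|=\ell,\ I^*\cap[0,1]\ne\emptyset}\ell\,\min\big(1,\omega(z_I)\big)^\theta\to0,\qquad\ell\to0 .$$
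By Proposition 6.2, the first sum is again $o(\log n)$.

For $f=1_{(a,b]}$ we have
$$\sigma_{1/n}^2(f)=\frac1{\pi^2}\int_{1/n}^\infty\frac{\min(s,b-a)}{s^2}\,ds=\frac{\log n}{\pi^2}+O(1).$$
Replacing $t$ by $\pi t/\sqrt{\log n}$ in case (i) proves (2.2). ∎
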